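\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\overline\partial}
\newcommand{\nb}{\overline\nabla}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\con}{\mathbin{\lrcorner}}
\newcommand{\sumJ}{\sideset{}{'}\sum_{J}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dom}{Dom}

\title[The $\db$-Neumann problem on convex domains]
{Optimal Sobolev estimates for the $\db$-Neumann problem\\
on non-smooth convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32W05, 32A25; Secondary 35N15}
\keywords{The $\db$-Neumann problem, Bergman projection, optimal Sobolev
estimate, convex domain, piecewise smooth domain.}

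\begin{document}

\begin{abstract}
We prove that on every bounded convex domain in $\C^n$, with no smoothness or
type assumption, the Bergman projection, the canonical solution operator for
$\db$ and the $\db$-Neumann operator are bounded on the Sobolev space $W^s$ for
$0\le s<1$, in all degrees. The same holds on piecewise smooth strictly
pseudoconvex domains. The range is optimal: for $n\ge2$ there is an
intersection of two balls whose Bergman projection is unbounded on $W^1$.
\end{abstract}

\maketitle

{\indent 1. \ Introduction and statement of the main results \dotfill \pageref{s1}}

{\indent 2. \ Admissible domains and their approximation \dotfill \pageref{s2}}

{\indent 3. \ Integral formulas on smooth domains \dotfill \pageref{s3}}

{\indent 4. \ Estimates for forms vanishing on the boundary \dotfill \pageref{s4}}

{\indent 5. \ Local coordinate systems and reduction of estimates \dotfill \pageref{s5}}

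{\indent 6. \ Proof of the main results \dotfill \pageref{s6}}

\bigskip

\section{Introduction and statement of the main results}\label{s1}

Write $\partial_j=\partial/\partial z_j$ and
$\db_j=\partial/\partial\overline z_j$. For a real function $\rho$ and a complex
vector $\xi=\sum_j(a_j\partial_j+b_j\db_j)$, put
\begin{equation}
H_\rho(\xi):=\sum_{j,k}\left(\rho_{j\overline k}a_j\overline a_k
+2\re(\rho_{jk}a_j\overline b_k)+\rho_{\overline jk}b_j\overline b_k\right).
\end{equation}
This is the Hermitian extension of the real Hessian. Thus $\rho$ is convex when
$H_\rho\ge0$, and plurisubharmonic when $H_\rho\geq 0$ on the vectors with $b=0$.
We consider bounded open sets $\Omega=\{z\in U:\rho(z)<0\}$ in $\C^n$, where
$\rho$ is Lipschitz on a neighborhood $U$ of $\overline\Omega$. We call $\Omega$
\emph{admissible} if there are constants $c_0,C_0\ge0$ and a smooth real vector
field $X$ on $\C^n$ such that
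\begin{equation}\label{adm}
H_\rho(\xi)\ge c_0|a|^2-C_0|b|^2\ \text{ on }U,\qquad
X\rho\ge1\ \text{ a.e. near }\partial\Omega.
\end{equation}
The first inequality is understood in the sense of distributions, for all
constant $\xi$. If $c_0>0$ we call $\Omega$ \emph{strictly admissible}.

Every bounded convex domain is admissible. Transversal intersections of finitely
many strictly pseudoconvex domains of class $\mathcal C^2$ are strictly
admissible. So are the non-smooth convex domains
\begin{equation}
\Omega_N:=\Big\{Z\in\C^{n_1}\times\cdots\times\C^{n_m}:
\sum_{j=1}^m\big(|Z_j|^2+|Z_j\bullet Z_j|\big)<1\Big\},
\end{equation}
where $z\bullet z=\sum z_k^2$. On these, Nguy\^en and Youssfi \cite{NY} obtained
optimal Lipschitz estimates for an explicit solution of the $\db$-equation.

Regularity for $\db$ has been studied at length on smooth convex domains. In the
finite type case sharp estimates are due to Cumenge \cite{Cu},
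Diederich--Fischer--Forn{\ae}ss \cite{DFF} and Yao \cite{Ya}, among others. For
arbitrary type, Boas and Straube \cite{BS} proved that the $\db$-Neumann operator
and the Bergman projection preserve all Sobolev spaces $W^s$, $s\geq0$. Much less
is known without smoothness. On Lipschitz domains with a plurisubharmonic
Lipschitz defining function, boundedness on $W^{1/2}$ was proved by Bonami and
Charpentier \cite{BoC} for the Bergman projection, and by Michel and Shaw
\cite{MS2} for the $\db$-Neumann operator; see also \cite{BC}. Subelliptic
$\frac12$-estimates on piecewise smooth strictly pseudoconvex domains are due to
Henkin--Iordan--Kohn \cite{HIK} and Michel--Shaw \cite{MS1}. As far as we know,
no exponent larger than $\frac12$ was available for either class in general. For
the Dirichlet problem, on the other hand, a theorem of Kadlec \cite{Ka} says that
convexity alone gives $W^2$ regularity. Our purpose is to find what convexity
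alone gives for the non-coercive $\db$-Neumann problem.

Let $P$ be the orthogonal projection of the $(0,q)$-forms with coefficients in
$L^2(\Omega)$ onto the $\db$-closed ones. For $q=0$ it is the Bergman
projection. Let $K$ be the canonical solution operator: $Kf$ is the solution of
$\db u=Pf$ of least $L^2$ norm. In degrees $q\ge1$ the $\db$-Neumann operator is
\begin{equation}\label{N}
\mathcal N=KK^*+K^*K,
\end{equation}
and $K=\db^*\mathcal N$, $K^*=\db\mathcal N$. We write $\|\cdot\|$ for the $L^2$
norm, $\|\cdot\|_s$ for the norm of $W^s(\Omega)$, and $\delta$ for the distance
to $\partial\Omega$. The closure of $\mathcal C_0^\infty(\Omega)$ in
$W^1(\Omega)$ is $W^1_0(\Omega)$. Derivatives and function spaces are applied to
forms coefficientwise.

Our first main result is the following.

\begin{thm}\label{A}
Let $\Omega\subset\C^n$ be a bounded convex domain or, more generally, an
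admissible open set. Then, in every degree,
\begin{itemize}
\item[(i)] $P$, $K$, $K^*$ and $\mathcal N$ are bounded on $W^s(\Omega)$ for
$0\le s<1$;
\item[(ii)] $P$, $K$ and $K^*$ are bounded from $W^1_0(\Omega)$ to
$W^1(\Omega)$.
\end{itemize}
If $\Omega$ is convex, then for $f\in W^1_0(\Omega)$ and $1\le l\le n$,
\begin{equation}\label{hypo}
\|\partial_lPf\|\le\|P\db_lf\|\le\|\db_lf\|.
\end{equation}
\end{thm}

The next theorem shows that the range in (i) cannot be enlarged.

\begin{thm}\label{B}
Let $n\ge2$, and let $\Omega$ be the intersection of two balls given by
\[
\Omega=\{z\in\C^n:\ |z|^2<\re z_1-|\im z_1|\}.
\]
Then the Bergman projection of $\Omega$ is not bounded on $W^s(\Omega)$ for any
$s\ge1$.
\end{thm}

The failure at $s=1$ is specific to several variables. On a bounded planar
convex domain $f-Pf=\partial v/\partial z$, where
$\Delta v=4\,\partial f/\partial\overline z$ and $v=0$ on the boundary, so that
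$P$ is bounded on $W^1$ by Kadlec's theorem. The Bergman kernel of the
intersection of two balls in $\C^2$, and its regularity, were studied by Barrett
and Vassiliadou \cite{BV}. Our proof needs no information on the kernel.

In the strict case the canonical solution gains half a derivative, as it does on
the ball.

\begin{thm}\label{C}
Let $\Omega$ be strictly admissible, for instance one of the domains $\Omega_N$.
Then, in every degree, $K$ is bounded from $W^s(\Omega)$ to $W^{s+1/2}(\Omega)$
for $0\le s<\frac12$. Moreover $\|Kf\|_1\le C\|\delta^{-1/2}f\|$.
\end{thm}

The paper is arranged as follows.

Section 2 contains the examples and the approximation by smooth domains. In
Section 3 we prove the identity on which everything rests (Theorem
\ref{ident}). It comes from the classical formula for tangential vector fields
which underlies Kadlec's theorem \cite[Theorem 3.1.1.1]{Gr}, with a weight as in
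the twisted Morrey--Kohn formula \cite{St}. The new point is the choice of the
field. Its $(0,1)$ part is the form to be estimated, and its $(1,0)$ part solves
an auxiliary $\db$-Neumann problem. The unknown curvature terms then add up to
the second fundamental form, which has a sign.

In Section 4 we deduce the $W^1$ estimates for data vanishing on the boundary.
Section 5 reduces general data to this case. The idea there is that of Bell's
lemma \cite{Be}, adapted to a boundary whose curvature is only a measure. The
theorems are proved in Section 6, where Theorem \ref{B} is obtained by a scaling
argument in the spirit of Barrett \cite{Ba}. We end with some remarks and open
problems.

The notation $A\lesssim B$ means $A\le CB$, where $C$ depends only on $\Omega$,
the data in \eqref{adm} and the Sobolev exponent. We write $A\approx B$ if
$A\lesssim B\lesssim A$.

\section{Admissible domains and their approximation}\label{s2}

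\begin{prop}
Bounded convex domains are admissible, with $c_0=C_0=0$. Transversal
intersections of finitely many bounded strictly pseudoconvex domains of class
$\mathcal C^2$, and the domains $\Omega_N$, are strictly admissible.
\end{prop}

\begin{proof}
For a convex domain containing $0$, take $\rho=p-1$, where $p$ is the Minkowski
functional, and let $X$ be twice the radial field.

If $\Phi$ is smooth and convex and $u=(u_1,\ldots,u_r)$ is real of class
$\mathcal C^2$, the chain rule gives
\begin{equation}\label{chain}
H_{\Phi(u)}\ge\sum_i\frac{\partial\Phi}{\partial u_i}(u)\,H_{u_i}.
\end{equation}
A strictly plurisubharmonic function of class $\mathcal C^2$ satisfies the first
inequality in \eqref{adm} on compact sets, with $c_0>0$. Let $\rho_1,\ldots,\rho_r$
be such defining functions, and $\rho=\max\rho_i$. Applying \eqref{chain} to
regularized maxima and passing to the limit, we get the same inequality for
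$\rho$. At a boundary point the differentials of those $\rho_i$ which vanish are
linearly independent. Hence they are all at least $2$ on some vector, and a
partition of unity yields $X$.

For $\Omega_N$ take $\rho=|Z|^2+\sum|Z_j\bullet Z_j|-1$ and the radial field.
The real and imaginary parts $u_1,u_2$ of $Z_j\bullet Z_j$ are pluriharmonic, so
$|H_{u_i}(\xi)|\le C|a||b|$. By \eqref{chain} with
$\Phi=(u_1^2+u_2^2+\epsilon)^{1/2}$ and $\epsilon\to0$, we obtain
$H_\rho(\xi)\ge|a|^2-C|a||b|\ge\frac12|a|^2-C'|b|^2$.
\end{proof}

From now on $\Omega$ is admissible. Note that $\rho$ is plurisubharmonic. With
a radial mollifier $\chi_{1/\nu}$ of radius $1/\nu$, set, for large integers
$\nu$,
\[
\rho_\nu:=\rho*\chi_{1/\nu}+\frac{1+|z|^2}{\nu},\qquad
\Omega_\nu:=\{z\in\Omega:\rho_\nu(z)<0\}.
\]
On $\partial\Omega_\nu$ we use the measure $dS=d\sigma/|\nabla\rho_\nu|$, and we
write $\ip{\cdot}{\cdot}_\partial$ and $\|\cdot\|_\partial$ for the inner
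product and norm of $L^2(dS)$.

\begin{lem}\label{approx}
\emph{(i)} The $\Omega_\nu$ are smoothly bounded, strictly pseudoconvex, and
increase to $\Omega$. The functions $\rho_\nu$ satisfy the first inequality in
\eqref{adm}, and $|\nabla\rho_\nu|\approx1$ on $\partial\Omega_\nu$.

\emph{(ii)} For smooth $w$ on $\overline\Omega_\nu$ we have, uniformly in $\nu$,
\begin{equation}\label{trace}
\|w\|_\partial^2\lesssim\|w\|_{L^2(\Omega_\nu)}\|w\|_{W^1(\Omega_\nu)}.
\end{equation}

\emph{(iii)} Near each boundary point, in suitable real orthonormal coordinates
$(x,y)\in\R^{2n-1}\times\R$, the set $\Omega$ is $\{y>\varphi(x)\}$, where
$\varphi$ is Lipschitz and $D^2\varphi\ge-C$. Also $-\rho\approx\delta$ on
$\Omega$.
\end{lem}

\begin{proof}
The $\rho_\nu$ are strictly plurisubharmonic, uniformly Lipschitz, larger than
$\rho$, and decrease to $\rho$. Near $\partial\Omega$ we have
$X\rho_\nu=(X\rho)*\chi_{1/\nu}+O(1/\nu)\ge\frac12$. This gives (i). For (ii),
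\[
\|w\|_\partial^2\le2\int_{\partial\Omega_\nu}|w|^2X\rho_\nu\,dS
=2\int_{\Omega_\nu}\dv(|w|^2X).
\]
For (iii), choose the $y$-axis opposite to $X$ at the given point. Nearby,
$-\partial\rho/\partial y$ and $-\partial\rho_\nu/\partial y$ are bounded below
by a positive constant. So $\partial\Omega$ is a Lipschitz graph $y=\varphi(x)$,
we have $-\rho\approx y-\varphi(x)$, and $\varphi$ is the limit of the functions
$\varphi_\nu$ whose graphs are $\partial\Omega_\nu$. The real Hessians of the
$\rho_\nu$ are uniformly bounded below by \eqref{adm}. Differentiating
$\rho_\nu(x,\varphi_\nu(x))=0$ twice gives $D^2\varphi_\nu\ge-C$.
\end{proof}

We recall the $L^2$ theory, for which we refer to \cite{CS,St}. Forms are
written $f=\sum'f_J\,d\overline z_J$, the sum being over increasing
multi-indices, and $|f|^2=\sum'|f_J|^2$. The coefficients are extended to all
multi-indices by antisymmetry. We put
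\[
(\vartheta\eta)_J=-\sum_k\partial_k\eta_{kJ},\qquad
(m\con\eta)_J=\sum_k\overline m_k\,\eta_{kJ},\qquad
|\nb\eta|^2=\sum_j|\db_j\eta|^2,
\]
where $m=\sum m_k\,d\overline z_k$. Then
\begin{equation}\label{cliff}
m\wedge(m\con f)+m\con(m\wedge f)=|m|^2f.
\end{equation}

On a bounded pseudoconvex open set, H\"ormander's theorem says that $K$ is
bounded on $L^2$, with a norm controlled by the diameter. The definitions give
\begin{gather}
\db Kf=Pf,\quad \db^*Kf=0,\quad \db K^*f=0,\quad \db^*K^*f=f-Pf,\label{rel1}\\
K\db A=A-PA,\quad K^*\db A=0,\quad P\db^*B=0,\quad K\db^*B=0,\quad
K^*\db^*B=PB,\label{rel2}
\end{gather}
for $f\in L^2$, $A\in\Dom\db$ and $B\in\Dom\db^*$. On functions, $K$ and $\db^*$
are understood to be $0$. If $f\in\mathcal C_0^\infty$, then $Pf\in\Dom\db^*$
and $\db^*Pf=\vartheta f$, because $f-Pf\in\ker\db^*$.

On $\Omega_\nu$, the operators $P$, $K$ and $K^*$ preserve smoothness up to the
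boundary, by Kohn's theorem. A smooth form $w$ lies in $\Dom\db^*$ exactly when
$\db\rho_\nu\con w=0$ on $\partial\Omega_\nu$. For such $w$ the Morrey--Kohn
formula and \eqref{adm} give, in degree $q$,
\begin{equation}\label{MK}
\|\nb w\|^2+qc_0\|w\|_\partial^2\le\|\db w\|^2+\|\db^*w\|^2.
\end{equation}

\begin{lem}\label{weak}
Let $S$ be one of $P,K,K^*$ on $\Omega$, and $S_\nu$ the corresponding operator
on $\Omega_\nu$. For $f\in L^2(\Omega)$, the forms $S_\nu(f|_{\Omega_\nu})$,
extended by zero, converge weakly to $Sf$. For $S=P$ this holds for any
increasing union of open sets.
\end{lem}

\begin{proof}
The sequences are bounded, and closed forms on $\Omega$ restrict to closed forms
on $\Omega_\nu$. Hence a weak limit $g$ of $P_\nu f$ is closed, and $f-g$ is
orthogonal to closed forms. So $g=Pf$. Likewise a weak limit $u$ of $K_\nu f$
solves $\db u=Pf$ and is orthogonal to closed forms, so $u=Kf$. Finally,
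$\ip{K_\nu^*f}{v}=\ip{f}{K_\nu v}\to\ip{f}{Kv}$ for every $v\in L^2(\Omega)$.
\end{proof}

\section{Integral formulas on smooth domains}\label{s3}

In this section $D=\Omega_\nu$, and we write $\rho$ for $\rho_\nu$. All
operators and norms refer to $D$, and ``smooth'' means smooth on $\overline D$.
Let $\mathcal D$ be the space of smooth forms in $\Dom\db^*$. Fix
$l\in\{1,\ldots,n\}$. For smooth forms, integration by parts gives
\begin{equation}\label{green}
\begin{split}
\ip{\eta}{\db v}&=\ip{\vartheta\eta}{v}+\ip{\db\rho\con\eta}{v}_\partial,\\
\ip{w}{\partial_lv}&=-\ip{\db_lw}{v}+\ip{\rho_{\overline l}\,w}{v}_\partial.
\end{split}
\end{equation}

\begin{lem}\label{pair}
For every $(0,q)$-form $w\in\mathcal D$ there are smooth $\db$-closed forms
$\gamma$ and $\eta$, of degrees $q$ and $q+1$, such that
\begin{equation}\label{def}
\ip{w}{\partial_lv}=\ip{\gamma}{v}+\ip{\eta}{\db v}
\quad\text{for all smooth $(0,q)$-forms $v$.}
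\end{equation}
For each multi-index $J$ of length $q$, the complex vector field
\begin{equation}\label{field}
\xi_J:=\sum_k\eta_{kJ}\,\partial_k-w_J\,\db_l
\end{equation}
is tangent to $\partial D$, and $\dv\xi_J=\gamma_J$.
\end{lem}

\begin{proof}
Let $\beta$ be a smooth form equal to
$\rho_{\overline l}\,|\db\rho|^{-2}\,\db\rho\wedge w$ near $\partial D$. Since
$\db\rho\con w=0$ on $\partial D$, formula \eqref{cliff} gives
$\db\rho\con\beta=\rho_{\overline l}\,w$ there. By \eqref{green},
\[
\ip{w}{\partial_lv}=\ip{\beta}{\db v}+\ip{F}{v},\qquad
F:=-\db_lw-\vartheta\beta.
\]
Now $F=PF+\db^*K^*F$, and $\ip{\beta}{\db v}=\ip{P\beta}{\db v}$. So
\eqref{def} holds with $\gamma=PF$ and $\eta=P\beta+K^*F$. These forms are
smooth and closed. Inserting \eqref{green} in \eqref{def}, we find
\[
\gamma+\vartheta\eta=-\db_lw\ \text{ in }D,\qquad
\db\rho\con\eta=\rho_{\overline l}\,w\ \text{ on }\partial D.
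\]
The first equation says that $\dv\xi_J=\gamma_J$, and the second that
$\xi_J\rho=0$ on $\partial D$.
\end{proof}

We call $(\gamma,\eta)$ the \emph{pair associated with} $w$ and $l$.

For a complex vector field $\xi=\sum\xi^\alpha\partial/\partial x_\alpha$,
written in real coordinates, put
\[
Q(\xi):=\sum_{\alpha,\beta}\frac{\partial\xi^\beta}{\partial x_\alpha}\,
\frac{\partial\overline{\xi^\alpha}}{\partial x_\beta}.
\]
This is the trace of the product of the Jacobian matrices of $\xi$ and
$\overline\xi$, so it can be computed in the frame $\partial_j,\db_j$. For
$\xi=\sum(a_k\partial_k+b_k\db_k)$ one gets
\begin{equation}\label{Q}
Q(\xi)=\sum_{j,k}\left(\db_ja_k\,\overline{\db_ka_j}
+\partial_jb_k\,\overline{\partial_kb_j}
+2\re\big(\partial_ja_k\,\overline{\db_kb_j}\big)\right).
\end{equation}

\begin{lem}\label{gris}
Let $\xi$ be a smooth complex vector field tangent to $\partial D$, and let
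$\tau$ be a smooth real function. Then
\[
\int_D\big(\tau Q(\xi)-H_\tau(\xi)\big)+\int_{\partial D}\tau H_\rho(\xi)\,dS
=\int_D\Big(\tau|\dv\xi|^2+2\re\big((\xi\tau)\,\overline{\dv\xi}\big)\Big).
\]
\end{lem}

\begin{proof}
Let $Y$ be the vector field with components
$Y^\alpha=\xi(\overline{\xi^\alpha})-\xi^\alpha\,\overline{\dv\xi}$. Then
$\dv Y=Q(\xi)-|\dv\xi|^2$. For any smooth real function $u$,
\[
Yu=\xi(\overline\xi u)-H_u(\xi)-(\xi u)\,\overline{\dv\xi}.
\]
On $\partial D$ we have $\xi\rho=\overline\xi\rho=0$, hence also
$\xi(\overline\xi\rho)=0$. Thus $Y\rho=-H_\rho(\xi)$ there. Tangency also gives
$\int_D\xi(\overline\xi\tau)=-\int_D(\overline\xi\tau)\dv\xi$. Substitute these
in
\[
\int_D\tau\dv Y=\int_{\partial D}\tau\,Y\rho\,dS-\int_DY\tau.\qedhere
\]
\end{proof}

\begin{thm}\label{ident}
Let $w\in\mathcal D$, let $(\gamma,\eta)$ be the associated pair, and let
$\xi_J$ be given by \eqref{field}. For every smooth real function $\tau$,
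\begin{multline}\label{main}
\int_D\Big(\tau|\partial_lw|^2+\tau|\nb\eta|^2-\sumJ H_\tau(\xi_J)\Big)
+\int_{\partial D}\tau\sumJ H_\rho(\xi_J)\,dS\\
=\int_D\Big(\tau|\gamma|^2+2\re\sumJ(\xi_J\tau)\,\overline{\gamma_J}\Big)
+2\re\ip{\tau\partial_l\eta}{\db w}.
\end{multline}
\end{thm}

\begin{proof}
Apply \eqref{Q} with $a_k=\eta_{kJ}$, $b_l=-w_J$ and $b_k=0$ for $k\ne l$, and
sum over $J$. The first terms give
\[
\sumJ\sum_{j,k}\db_j\eta_{kJ}\,\overline{\db_k\eta_{jJ}}
=|\nb\eta|^2-|\db\eta|^2=|\nb\eta|^2.
\]
The second terms give $|\partial_lw|^2$. The third give
$-2\re\sum'_J\sum_k\partial_l\eta_{kJ}\,\overline{\db_kw_J}$, whose integral
against $\tau$ is $-2\re\ip{\tau\partial_l\eta}{\db w}$. Lemmas \ref{pair} and
\ref{gris} complete the proof.
\end{proof}

\section{Estimates for forms vanishing on the boundary}\label{s4}

\begin{thm}\label{zero}
If $S$ is one of $P,K,K^*$, then $\|Sf\|_1\lesssim\|f\|_1$ for
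$f\in W^1_0(\Omega)$. If $\Omega$ is convex, then \eqref{hypo} holds.
\end{thm}

\begin{proof}
By density we may take $f\in\mathcal C_0^\infty(\Omega)$. By Lemma \ref{weak} it
suffices to prove the first assertion on $D=\Omega_\nu$ for large $\nu$, with
constants independent of $\nu$. Each of the forms $w=Pf$, $Kf$, $K^*f$ lies in
$\mathcal D$. By \eqref{rel1} and \eqref{MK} it satisfies
\begin{equation}\label{bar}
\|w\|+\|\nb w\|\lesssim\|f\|_1.
\end{equation}

Let $(\gamma_l,\eta_l)$ be the pair associated with $w$ and $l$. Choose $R$ with
$|z|<R$ on $\Omega$, and take $\tau=2R^2-|z|^2$ in \eqref{main}. Then
$\tau\approx1$, and if $w$ has degree $q$,
\[
-\sumJ H_\tau(\xi_J)=(q+1)|\eta_l|^2+|w|^2,\qquad
\sumJ H_\rho(\xi_J)\ge-C_0|w|^2.
\]
The term with $\xi_J\tau$ is $O\big(\|\gamma_l\|(\|\eta_l\|+\|w\|)\big)$.
Therefore
\[
\|\partial_lw\|^2+\|\eta_l\|^2\lesssim\|\gamma_l\|^2+\|w\|_\partial^2
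+|\ip{\tau\partial_l\eta_l}{\db w}|.
\]
Sum over $l$, add the square of \eqref{bar}, and absorb $\|w\|^2_\partial$ by
means of \eqref{trace}. This gives
\begin{equation}\label{apriori}
\|w\|_1^2+\sum_l\|\eta_l\|^2\lesssim\|f\|_1^2
+\sum_l\Big(\|\gamma_l\|^2+|\ip{\tau\partial_l\eta_l}{\db w}|\Big).
\end{equation}
We now treat the three operators in turn, using the fact that $\partial_l$
commutes with $\db$.

\smallskip
\noindent{\bf Case 1:} $w=Pf$. Denote the associated pairs by
$(\gamma_l^0,\eta_l^0)$. If $v$ is smooth and closed, so is $\partial_lv$, and
\eqref{def} gives
\[
\ip{\gamma^0_l}{v}=\ip{Pf}{\partial_lv}=\ip{f}{\partial_lv}=-\ip{P\db_lf}{v}.
\]
Taking $v=\gamma^0_l+P\db_lf$ we get $\gamma_l^0=-P\db_lf$. Since $\db w=0$,
estimate \eqref{apriori} yields
\begin{equation}\label{case1}
\|Pf\|_1+\|\gamma_l^0\|+\|\eta_l^0\|\lesssim\|f\|_1.
\end{equation}

\smallskip
\noindent{\bf Case 2:} $w=Kf$. This form is orthogonal to closed forms, so
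$\|\gamma_l\|^2=\ip{w}{\partial_l\gamma_l}=0$. Also $\db w=Pf$. Apply
\eqref{def} to $Pf$, with $v=\tau\eta_l$:
\[
\ip{Pf}{\tau\partial_l\eta_l}
=\ip{\gamma_l^0}{\tau\eta_l}+\ip{\eta_l^0}{\db\tau\wedge\eta_l}
-\ip{Pf}{(\partial_l\tau)\eta_l}.
\]
By \eqref{case1} this is $O(\|f\|_1\|\eta_l\|)$. Hence \eqref{apriori} gives
$\|Kf\|_1\lesssim\|f\|_1$.

\smallskip
\noindent{\bf Case 3:} $w=K^*f$. Here $\db w=0$, and $\gamma_l$ is closed of
positive degree. So $\gamma_l=\db v$, where $v=K\gamma_l$ is smooth and
$\|v\|\lesssim\|\gamma_l\|$. By \eqref{def} for $w$, then \eqref{rel1}, then
\eqref{def} for $Pf$,
\begin{align*}
\|\gamma_l\|^2&=\ip{K^*f}{\db\partial_lv}=\ip{f-Pf}{\partial_lv}\\
&=-\ip{\db_lf}{v}-\ip{\gamma_l^0}{v}-\ip{\eta_l^0}{\gamma_l}.
\end{align*}
Thus $\|\gamma_l\|\lesssim\|f\|_1$ by \eqref{case1}, and \eqref{apriori} gives
$\|K^*f\|_1\lesssim\|f\|_1$.

\smallskip
Finally, suppose that $\Omega$ is convex, so that $H_{\rho_\nu}\ge0$. Formula
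\eqref{main} with $\tau=1$ and $w=P_\nu f$ gives
\[
\|\partial_lP_\nu f\|^2_{L^2(\Omega_\nu)}\le\|P_\nu\db_lf\|^2_{L^2(\Omega_\nu)}
=\ip{P_\nu\db_lf}{\db_lf}.
\]
Letting $\nu\to\infty$ and using Lemma \ref{weak}, we obtain \eqref{hypo}.
\end{proof}

\begin{thm}\label{strict}
If $\Omega$ is strictly admissible and $f\in\mathcal C_0^\infty(\Omega)$, then
\[
\|Kf\|_1\lesssim\|\delta^{-1/2}f\|,\qquad
\|\delta^{1/2}\nabla K^*f\|\lesssim\|f\|.
\]
\end{thm}

\begin{proof}
We work again on $D=\Omega_\nu$ and write $\rho$ for $\rho_\nu$. Every smooth
$u$ satisfies
\begin{equation}\label{half}
\int_D|\rho|\,|\nabla u|^2\lesssim\|u\|_\partial^2+\|\nb u\|^2.
\end{equation}
Indeed, write $u=u_0+h$ with $h$ harmonic and $u_0=0$ on $\partial D$. Then
$\nb h$ is orthogonal to $\nb u_0$, so
$\|\nabla u_0\|=2\|\nb u_0\|\le2\|\nb u\|$. Since $\Delta\rho\ge0$, Green's
formula gives
\[
2\int_D|\rho|\,|\nabla h|^2
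=\int_{\partial D}|h|^2|\nabla\rho|\,d\sigma-\int_D|h|^2\Delta\rho
\lesssim\|u\|^2_\partial.
\]

The form $K^*f$ has positive degree. So \eqref{MK} and \eqref{half} give
$\int_D|\rho|\,|\nabla K^*f|^2\lesssim\|f\|^2$.

Next let $w=Kf$. We saw that $\gamma_l=0$. As $\partial_l\eta_l$ is closed,
$\ip{\partial_l\eta_l}{\db w}=\ip{\partial_l\eta_l}{f}$. Formula \eqref{main}
with $\tau=1$ and \eqref{adm} therefore give
\[
\|\partial_lw\|^2+\|\nb\eta_l\|^2+c_0\|\eta_l\|_\partial^2
\le C_0\|w\|_\partial^2
+2\,\big\||\rho|^{1/2}\partial_l\eta_l\big\|\,\big\||\rho|^{-1/2}f\big\|.
\]
By \eqref{half}, the factor containing $\eta_l$ can be absorbed. Using
$\|w\|+\|\nb w\|\lesssim\|f\|$ and \eqref{trace}, we obtain
$\|w\|_1\lesssim\||\rho|^{-1/2}f\|$.

Now let $\nu\to\infty$. Both assertions follow from Lemma \ref{weak}, since
$-\rho_\nu$ converges uniformly on $\Omega$ to a function comparable to
$\delta$.
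\end{proof}

\section{Local coordinate systems and reduction of estimates}\label{s5}

For $g\in L^2(\Omega)$ and $\epsilon>0$, put
\[
\omega(\epsilon,g):=\inf\{\|g-g'\|+\epsilon\|g'\|_1:\ g'\in W^1(\Omega)\}.
\]
As $\Omega$ is Lipschitz, $W^s(\Omega)$ is the real interpolation space between
$L^2(\Omega)$ and $W^1(\Omega)$; see \cite[Appendix B]{Mc}. Thus, for $0<s<1$,
\begin{equation}\label{interp}
\|g\|_s^2\approx\|g\|^2+\int_0^1\omega(\epsilon,g)^2\frac{d\epsilon}{\epsilon^{2s+1}}
\approx\|g\|^2+\sum_{j\ge0}4^{js}\omega(2^{-j},g)^2.
\end{equation}

\begin{lem}\label{shift}
There is $c>0$ such that, for $g\in L^2(\Omega)\cap W^1_{\rm loc}(\Omega)$ and
$0<\epsilon\le1$,
\[
\omega(\epsilon,g)\lesssim\epsilon\|g\|
+\int_0^\epsilon\|\nabla g\|_{L^2(\delta>ct)}\,dt.
\]
\end{lem}

\begin{proof}
We may assume that $\epsilon$ is small. By a partition of unity we may also
assume that $g$ is supported in a chart of Lemma \ref{approx}(iii), the interior
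piece being trivial. Take $g'(x,y)=g(x,y+\epsilon)$. If $(x,y)\in\Omega$, then
$\delta(x,y+t)>ct$. So Minkowski's inequality bounds $\|g-g'\|$ by the integral.
The same integral bounds $\epsilon\|\nabla g'\|$, because its integrand is
decreasing.
\end{proof}

For $\lambda\ge1$ and $f$ smooth on $\C^n$, set
\[
[f]_\lambda:=\sum_{j=0}^{n+1}\lambda^{-j}\|\nabla^jf\|_{L^2(\C^n)}.
\]
The next lemma provides a regularized distance whose second derivatives are
square integrable on each dyadic layer, with a uniform bound.

\begin{lem}\label{dist}
Every point of $\partial\Omega$ has a neighborhood $V$ with the following
property. On $\Omega\cap V$ there are a smooth function $d$ and a function
$\kappa\geq0$ such that
\begin{equation}\label{d}
d\approx\delta,\qquad|\nabla d|\approx1,\qquad
|\nabla^2d|+d\,|\nabla^3d|\lesssim\kappa\lesssim1/d,
\end{equation}
and such that, for $f\in\mathcal C_0^\infty(V)$, $\lambda\ge1$ and
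$0<t\le1/\lambda$,
\begin{equation}\label{layer}
\int_{t/2<d\le t}\kappa^2|f|^2\lesssim\lambda^2[f]_\lambda^2.
\end{equation}
\end{lem}

\begin{proof}
Use the coordinates of Lemma \ref{approx}(iii). After multiplication by a
cut-off, $\varphi$ is a Lipschitz function on $\R^{2n-1}$ with
$D^2\varphi\ge-C$. Hence $\mu:=|D^2\varphi|$ is a measure and
$\mu\lesssim\Delta\varphi+C'$. Testing against a bump function and integrating
by parts once, we obtain
\begin{equation}\label{mu}
\mu(B(x,r))\lesssim r^{2n-2}\qquad(0<r\le1).
\end{equation}
Let $\psi$ be a mollifier supported in the unit ball of $\R^{2n-1}$, and put
\[
\Psi(x,t):=\Big(x,\ t+\int\varphi(x-ctu)\psi(u)\,du\Big),\qquad
\kappa(\Psi(x,t)):=\frac{\mu(B(x,t))}{t^{2n-1}}.
\]
For small $c>0$, the map $\Psi$ is a bi-Lipschitz diffeomorphism of $\{t>0\}$
onto $\{y>\varphi(x)\}$. Its second derivatives are $O(\kappa)$ and its third
derivatives are $O(\kappa/t)$. By \eqref{mu}, $\kappa\lesssim1/t$ for $t\le1$.
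The chain rule shows that the last coordinate $d$ of $\Psi^{-1}$ satisfies
\eqref{d}, if $V$ is small.

Divide $\R^{2n-1}$ into cubes $I$ of side $1/\lambda$, and let $I^*$ be the
$1/\lambda$-neighborhood of $I$. By Fubini's theorem and \eqref{mu},
\[
\int_{\Psi(I\times(t/2,t])}\kappa^2
\lesssim\frac1t\int_{t/2}^t\int_I\kappa(\Psi(x,r))\,dx\,dr
\lesssim\mu(I^*)\lesssim\lambda^{2-2n}.
\]
The sets $\Psi(I\times(0,1/\lambda])$ lie in balls $B_I$ of radius $C/\lambda$
with bounded overlap. Sobolev's inequality on each ball gives
$\sum_I\sup_{B_I}|f|^2\lesssim\lambda^{2n}[f]_\lambda^2$. This proves
\eqref{layer}.
\end{proof}

We can now remove the condition of vanishing on the boundary, at the cost of a
logarithm.

\begin{thm}\label{reduce}
Let $S$ be one of $P,K,K^*$, and let $f$ be a smooth form on $\C^n$. For
$\lambda\ge1$ and $0<\epsilon\le1/\lambda$,
\[
\omega(\epsilon,Sf)\lesssim
\epsilon\lambda\Big(\log\frac2{\epsilon\lambda}\Big)^{1/2}[f]_\lambda.
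\]
\end{thm}

\begin{proof}
If $f\in\mathcal C_0^\infty(\Omega)$, this follows from Theorem \ref{zero}. By a
partition of unity we may thus assume that $f\in\mathcal C_0^\infty(V)$, with $V$
as in Lemma \ref{dist}. We normalize so that $[f]_\lambda=1$.

\smallskip
\noindent{\bf Step 1:} \emph{Decomposition of $f$.} Let $\theta$ be smooth, with
$\theta=1$ on $(-\infty,\frac12]$ and $\theta=0$ on $[1,\infty)$. Put $m=\db d$
and
\[
A:=d\,\theta(\lambda d)\,\frac{m\con f}{|m|^2},\qquad
B:=-d\,\theta(\lambda d)\,\frac{m\wedge f}{|m|^2},\qquad
r:=f-\db A-\vartheta B.
\]
For any form $F$ we have $\db(dF)=m\wedge F+d\,\db F$ and
$\vartheta(dF)=-m\con F+d\,\vartheta F$, where $dF$ denotes the product. So
\eqref{cliff} gives
\[
r=\big(1-\theta(\lambda d)-\lambda d\,\theta'(\lambda d)\big)f
-d\,\theta(\lambda d)\left(\db\,\frac{m\con f}{|m|^2}
-\vartheta\,\frac{m\wedge f}{|m|^2}\right).
\]
The coefficient of $f$ vanishes where $\lambda d\le\frac12$. Set
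\[
E:=\lambda|f|+|\nabla f|+\lambda^{-1}|\nabla^2f|
+\kappa|f|\,\mathbf 1_{\{\lambda d\le1\}}.
\]
From \eqref{d} we read off the pointwise bounds
\begin{equation}\label{point}
\begin{gathered}
|r|\lesssim d\,E,\qquad|\nabla r|+|\nabla^2A|\lesssim E,\\
|A|+|B|\lesssim d\,|f|,\qquad
|\nabla A|+|\nabla B|\lesssim|f|+\lambda^{-1}|\nabla f|.
\end{gathered}
\end{equation}
In particular $A,B\in W^1_0(\Omega)$, and $\|A\|_1+\|B\|_1\lesssim1$. Hence
$B\in\Dom\db^*$ and $\db^*B=\vartheta B$. By \eqref{rel2},
\begin{equation}\label{three}
Pf=Pr+\db A,\qquad Kf=Kr+A-PA,\qquad K^*f=K^*r+PB.
\end{equation}

\smallskip
\noindent{\bf Step 2:} \emph{Estimates of the terms.} Summing \eqref{layer} over
dyadic layers, we find for $0<t\le1/\lambda$ that
\begin{equation}\label{E}
\int_{d\le t}d^2E^2\lesssim t^2\lambda^2,\qquad
\int_{d\ge t}E^2\lesssim\lambda^2\log\frac2{t\lambda}.
\end{equation}
Let $r_1=(1-\theta(d/\epsilon))\,r$, which lies in
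$\mathcal C_0^\infty(\Omega)$. By \eqref{point} and \eqref{E},
\[
\|r-r_1\|\lesssim\epsilon\lambda,\qquad
\|r_1\|_1\lesssim\lambda\Big(\log\frac2{\epsilon\lambda}\Big)^{1/2}.
\]
We apply the $L^2$ bound to $r-r_1$ and Theorem \ref{zero} to $r_1$. This gives
the required estimate for $\omega(\epsilon,Sr)$.

By Lemma \ref{shift}, \eqref{point} and \eqref{E},
\[
\omega(\epsilon,\db A)\lesssim\epsilon
+\int_0^\epsilon\lambda\Big(\log\frac2{t\lambda}\Big)^{1/2}dt
\lesssim\epsilon\lambda\Big(\log\frac2{\epsilon\lambda}\Big)^{1/2}.
\]
Finally, Theorem \ref{zero} gives $\|A-PA\|_1+\|PB\|_1\lesssim1$, so these two
terms contribute $O(\epsilon)$. In view of \eqref{three} the proof is complete.
\end{proof}

\section{Proof of the main results}\label{s6}

\noindent{\bf Proof of Theorem \ref{A}.}
Assertion (ii) and inequality \eqref{hypo} are Theorem \ref{zero}. For (i), let
$0<s<1$, and let $S$ be one of $P,K,K^*$. Extend $f\in W^s(\Omega)$ to an element
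of $W^s(\C^n)$ of comparable norm. Take a Littlewood--Paley decomposition
$f=\sum_{k\ge0}f_k$, where $f_k$ has spectrum in a ball of radius $C2^k$. The
numbers $c_k:=2^{ks}[f_k]_{2^k}$ satisfy $\sum c_k^2\lesssim\|f\|_s^2$.

For $k\le j$ we estimate $\omega(2^{-j},Sf_k)$ by Theorem \ref{reduce}. For $k>j$
we use $\omega(2^{-j},Sf_k)\le\|Sf_k\|\lesssim\|f_k\|$. This gives
\[
2^{js}\omega(2^{-j},Sf)\lesssim
\sum_{k\le j}2^{-(1-s)(j-k)}(1+j-k)^{1/2}c_k+\sum_{k>j}2^{-s(k-j)}c_k.
\]
Since $0<s<1$, the right side is the convolution of $(c_k)$ with a summable
sequence. Hence $\|Sf\|_s\lesssim\|f\|_s$ by \eqref{interp}. The statement for
$\mathcal N$ follows from \eqref{N}. \hfill$\square$

\bigskip

\noindent{\bf Proof of Theorem \ref{B}.}
By interpolation with $L^2$ it suffices to treat $s=1$. Suppose that the Bergman
projection of $\Omega$ is bounded on $W^1(\Omega)$. Write $z=(z_1,z')$, and let
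$\nabla_1$ and $\nabla'$ be the real gradients in $z_1$ and $z'$.

\smallskip
\noindent{\bf Step 1:} \emph{Scaling.} The linear map
$z\mapsto(\epsilon z_1,\sqrt\epsilon\,z')$ takes
\[
G_\epsilon:=\{\epsilon|z_1|^2+|z'|^2<\re z_1-|\im z_1|\}
\]
onto $\Omega$, and intertwines the Bergman projections. As $\epsilon$ decreases
to $0$, the domains $G_\epsilon$ increase to $G_0$. Let $P^\epsilon$ be the
Bergman projection of $G_\epsilon$. For $f\in\mathcal C_0^\infty(\C^n)$ our
assumption gives
\[
\|\partial_1P^\epsilon f\|\lesssim
\|\nabla_1f\|+\sqrt\epsilon\,\|\nabla'f\|+\epsilon\|f\|,
\]
all norms being taken on $G_\epsilon$. By Lemma \ref{weak},
\begin{equation}\label{model}
\|\partial_1P^0f\|\lesssim\|\nabla_1f\|.
\end{equation}
Here and in the rest of the proof, norms and inner products are those of
$L^2(G_0)$.

\smallskip
\noindent{\bf Step 2:} \emph{An inequality of Hardy type.} Put $k=2n+2$ and
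$h(z)=(1+z_1)^{-k}$. Since $|z'|^2<\re z_1$ on $G_0$, the function $h$ is
holomorphic and square integrable there, and $(1+|z'|)^{n-1}h$ is integrable. We
claim that
\begin{equation}\label{hardy}
|\ip gh|\lesssim\|\partial_1g\|
\end{equation}
for all holomorphic $g\in L^2(G_0)$.

Let $g_t(z)=g(z_1+t,z')$ for $t\geq0$. The translates $G_0+(t,0)$ are contained
in $G_0$ and decrease to the empty set. So $\|g_t\|\to0$ as $t\to\infty$, and
\[
\ip gh=-\int_0^\infty\ip{\partial_1g_t}{h}\,dt.
\]
For $t\le1$ the integrand is at most $\|\partial_1g\|\,\|h\|$ in modulus. For
$t\ge1$ and $z\in G_0$, the set
\[
\Big\{\zeta:\ |\zeta_1-z_1-t|<\frac t4,\quad
|\zeta'-z'|<\frac{\sqrt t}{8(1+|z'|)}\Big\}
\]
is contained in $G_0$. The mean value inequality on this set gives
\[
|\partial_1g_t(z)|\lesssim t^{-(n+1)/2}(1+|z'|)^{n-1}\|\partial_1g\|.
\]
Since $n\ge2$, the power of $t$ is integrable at infinity. This proves
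\eqref{hardy}.

\smallskip
\noindent{\bf Step 3:} \emph{The contradiction.} By \eqref{model} and
\eqref{hardy},
\[
|\ip fh|=|\ip{P^0f}{h}|\lesssim\|\nabla_1f\|\qquad
(f\in\mathcal C_0^\infty(\C^n)).
\]
In the plane there are cut-off functions $\psi_j\in\mathcal C_0^\infty(\C)$ such
that $0\le\psi_j\le1$, $\psi_j\to1$ pointwise and
$\|\nabla\psi_j\|_{L^2(\C)}\to0$. Fix a nonzero function $\phi\ge0$ in
$\mathcal C_0^\infty(\C^{n-1})$. Taking $f=\psi_j(z_1)\phi(z')$ and letting
$j\to\infty$, we get
\begin{equation}\label{contra}
\int_{G_0}\phi(z')\,h(z)=0.
\end{equation}
For fixed $z'$, the section of $G_0$ is the sector
$\{|z'|^2+re^{i\alpha}:r>0,\ |\alpha|<\pi/4\}$. The integral of $h$ over it is
\[
\int_{-\pi/4}^{\pi/4}\int_0^\infty
\frac{r\,dr\,d\alpha}{(1+|z'|^2+re^{i\alpha})^k}
=\frac{(1+|z'|^2)^{2-k}}{(k-1)(k-2)}\int_{-\pi/4}^{\pi/4}e^{-2i\alpha}\,d\alpha.
\]
The last integral equals $1$. So the left side of \eqref{contra} is positive,
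which is absurd. \hfill$\square$

\bigskip

\noindent{\bf Proof of Theorem \ref{C}.}
The last assertion follows from Theorem \ref{strict} by density. By
\eqref{interp}, Lemma \ref{shift} and Hardy's inequality,
\[
\|g\|_{1/2}^2\lesssim\|g\|^2+\int_0^1\|\nabla g\|^2_{L^2(\delta>ct)}\,dt
\lesssim\|g\|^2+\|\delta^{1/2}\nabla g\|^2.
\]
So Theorem \ref{strict} shows that $K^*$ is bounded from $L^2(\Omega)$ to
$W^{1/2}(\Omega)$.

Let $\widetilde W^s$ be the closure of $\mathcal C_0^\infty(\Omega)$ in
$W^s(\C^n)$. We use the following facts about Lipschitz domains
\cite[Chapter 3 and Appendix B]{Mc}. The spaces $\widetilde W^s$ form an
interpolation scale. The dual of $W^{1/2}(\Omega)$ is $\widetilde W^{-1/2}$. We
have $\|\delta^{-1/2}f\|\lesssim\|f\|_{\widetilde W^{1/2}}$. Finally,
$\widetilde W^s=W^s(\Omega)$ for $0\le s<\frac12$.

By duality, $K$ is bounded from $\widetilde W^{-1/2}$ to $L^2(\Omega)$. By
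Theorem \ref{strict}, it is bounded from $\widetilde W^{1/2}$ to $W^1(\Omega)$.
Interpolation gives the theorem. \hfill$\square$

\bigskip

We close with some remarks and open problems.

1. Let $\mathcal B$ be the Bergman kernel of a bounded convex domain. Then
$\mathcal B(\cdot,\zeta)=Pf$, where $f$ is a radial bump function centered at
$\zeta$. So \eqref{hypo} gives
\[
\int_\Omega\Big|\frac{\partial\mathcal B}{\partial z_l}(z,\zeta)\Big|^2dV(z)
\le\frac{\partial^2}{\partial\zeta_l\,\partial\overline\zeta_l}
\mathcal B(\zeta,\zeta).
\]

2. The space $W^1$ in Theorem \ref{A}(ii) is optimal even for
$f\in\mathcal C_0^\infty$. Given $s>1$, choose a convex polygon with a vertex at
$0$ of angle $\alpha$, where $1<\pi/\alpha<\min(s,2)$. Its Bergman kernel behaves
like $z_1^{\pi/\alpha-1}$ at $0$. On the product of this polygon with a polydisc
there is therefore a function $f\in\mathcal C_0^\infty$ such that neither $Pf$
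nor $K\db f=f-Pf$ lies in $W^s$.

3. Theorem \ref{B} shows that the logarithm in Theorem \ref{reduce} cannot be
avoided by estimating with the $W^1$ norm of $f$ alone. It leaves open whether
$P$ maps $\mathcal C^\infty(\overline\Omega)$ into $W^1(\Omega)$ for every
bounded convex domain.

4. Does Theorem \ref{A}(i) hold on all transversal intersections of smooth
domains having plurisubharmonic defining functions? Such functions need not
satisfy \eqref{adm}.

\end{document}
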